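\documentclass[11pt,a4paper]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[linesnumbered,boxed,ruled,noend]{algorithm2e}
\usepackage[shortlabels]{enumitem}
\usepackage[margin=1in]{geometry}
\usepackage[hidelinks]{hyperref}
\usepackage{cleveref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}{Lemma}[section]
\newtheorem{definition}{Definition}[section]
\newtheorem{corollary}{Corollary}[section]
\newtheorem{claim}{Claim}[section]
\newtheorem{invariant}{Invariant}[section]

\newcommand{\eps}{\epsilon}
\newcommand{\ceil}[1]{\lceil #1\rceil}
\newcommand{\floor}[1]{\lfloor #1\rfloor}
\newcommand{\tO}{\tilde{O}}
\newcommand{\grp}{\mathbb{A}}
\newcommand{\Ex}{\mathbb{E}}
\newcommand{\tests}{\mathcal{T}}
\newcommand{\ranges}{\mathcal{R}}
\newcommand{\pack}{\mathcal{P}}
\newcommand{\one}{\mathbf{1}}

\begin{document}

\title{Deterministic Streaming Vertex Coloring in Constant Passes}
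\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
A vertex coloring of a graph gives different colors to the two endpoints of every edge. We study deterministic coloring algorithms in the semi-streaming model, where the edges of an $n$-vertex graph of maximum degree $\Delta$ are read in an arbitrary order using $\tO(n)$ bits of memory. The goal is to use few colors and few passes over the stream.

One pass is enough for a randomized $(\Delta+1)$-coloring, but a deterministic one-pass algorithm cannot even achieve $\mathrm{poly}(\Delta)$ colors [Assadi, Chen, and Sun, 2022]. The best known deterministic algorithms take $O(\sqrt{\log\Delta})$ passes for $O(\Delta)$ colors [Chechik, Chen, and Zhang, 2026], and $O(\log\Delta\log\log\Delta)$ passes for $\Delta+1$ colors [Assadi, Chakrabarti, Ghosh, and Stoeckl, 2023]. The number of passes needed for $O(\Delta)$ colors has remained open.

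We show that this number is a constant. For every fixed $\eps>0$, we give a deterministic semi-streaming algorithm that finds a $(1+\eps)\Delta$-coloring in $O(1)$ passes. We also find a $(\Delta+1)$-coloring in $O(1+\log\Delta/\log\log n)$ passes, which is the first deterministic sublogarithmic bound for this palette. Both algorithms use exhaustive search within their memory and are not claimed to run in polynomial time.
\end{abstract}

\thispagestyle{empty}
\clearpage
\setcounter{page}{1}

\section{Introduction}

Let $G=(V,E)$ be a simple graph with $n$ vertices and maximum degree $\Delta$. A proper coloring of $G$ assigns a color to each vertex so that no edge is monochromatic. The greedy algorithm finds one with $\Delta+1$ colors, and cliques show that no smaller function of $\Delta$ is possible. The greedy algorithm, however, inspects whole neighborhoods. These are not available in the semi-streaming model, where edges arrive one at a time and the memory holds only $\tO(n)$ bits.\footnote{$\tO(\cdot)$ hides factors polylogarithmic in $n$.}

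With randomization, streaming coloring is well understood. One pass suffices for $(1+\eps)\Delta$ colors \cite{BG18}, and even for $\Delta+1$ colors by palette sparsification \cite{ACK19,AY25}. Later works obtained colorings in terms of the degeneracy \cite{BCG20} and went below $\Delta+1$ colors \cite{AKM22,FH26}. Deterministic coloring has been studied extensively in distributed models \cite{CDP20,GK21}, and in the congested clique a constant number of rounds suffices \cite{CDP20}.

Deterministic streaming algorithms have lagged behind. It was shown in \cite{ACS22} that one pass cannot achieve $\exp(\Delta^{o(1)})$ colors. The same paper gave an $O(\Delta^2)$-coloring in two passes and an $O(\Delta)$-coloring in $O(\log\Delta)$ passes. In \cite{ACGS23}, the palette was reduced to $\Delta+1$ using $O(\log\Delta\log\log\Delta)$ passes. Most recently, the authors of \cite{CCZ26} obtained $(1+\eps)\Delta$ colors in $O(\eps^{-1}\sqrt{\log\Delta})$ passes for constant $\eps$, and they singled out the problem of determining how many passes a deterministic $O(\Delta)$-coloring requires.

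\subsection{Our Results}

We resolve this problem up to a constant factor: the number of passes does not need to grow with $\Delta$ or $n$.

\begin{theorem}\label{main}
For any $\eps\in(0,1)$, there is a deterministic streaming algorithm that properly colors any simple $n$-vertex graph of maximum degree $\Delta\ge1$ with at most $\ceil{(1+\eps)\Delta}$ colors, using $O(\eps^{-1}\log(2/\eps))$ passes and $n\cdot(\eps^{-1}\log n)^{O(1)}$ bits of space. In particular, $O(\Delta)$ colors can be achieved with $O(1)$ passes and $\tO(n)$ space.
\end{theorem}

The last step of this algorithm, run on its own, also improves the bound of \cite{ACGS23} for $\Delta+1$ colors.

\begin{theorem}\label{exact}
There is a deterministic streaming algorithm that finds a proper $(\Delta+1)$-coloring using $O(1+\log\Delta/\log\log n)$ passes and $\tO(n)$ space. For any $\alpha\in(0,1]$, there is also one using $O(1/\alpha)$ passes and $\tO(n\Delta^\alpha)$ space.
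\end{theorem}

Both theorems concern passes and space in insertion-only streams. The algorithms are uniform and use no advice, but unlike the earlier algorithms based on hashing, they take exponential time. The constants are large and we have not optimized them. We do not determine whether two passes suffice for $O(\Delta)$ colors, or whether $O(1)$ passes suffice for $\Delta+1$ colors in $\tO(n)$ space.

\subsection{Technical Overview}

\paragraph*{Previous Approaches.}
In one pass, we can count the monochromatic edges under each of many hash functions and select a function that is no worse than average \cite{ACS22}. This controls the number of conflicts but says nothing about where they are, so each round is only guaranteed to color a constant fraction of the remaining vertices. Once only $n/s$ vertices remain, each of them can use $s$ words of memory, and the coloring can be finished in $O(\log\Delta/\log s)$ further passes. Balancing the two phases gives the $O(\sqrt{\log\Delta})$ bound of \cite{CCZ26}. For a constant bound, we have to get down to $n/\Delta^{\Omega(1)}$ uncolored vertices in $O(1)$ passes.

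\paragraph*{Letting Each Vertex Choose Its Scale.}
Our starting point is the streaming \emph{edge} coloring algorithm of Chechik, Chen, and Zhang \cite{CCZ25}. It prepares separate palettes for many frequency parameters, and each vertex takes the smallest frequency that it has not yet exceeded. A vertex that takes frequency $f$ must have exceeded the previous one, which only about $n/f$ vertices can do. So the expensive data structures are used by few vertices.

We apply this rule to conflict counts. For every scale $f\in\{f_0,f_0^2,f_0^4,\ldots\}$ in parallel, we give each vertex a list of $L\approx f^{13}\log n$ colors from a private palette of size $\Delta/f$. On average, a vertex then has $O(fL^2)$ pairs consisting of a neighbor and a color shared with that neighbor. Call the vertex \emph{light} if it has at most $f^2L^2$ such pairs. Each vertex takes the smallest scale at which it is light. Only $O(n/f)$ vertices go beyond scale $f$, so we can stop at $f=\Delta^{\Omega(1)}$.

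A light vertex is still overloaded, because coloring from the lists requires the number of such pairs to be a small multiple of $L^2$. What we have gained is that the overload factor $f^2$ is only a small power of the list length, for \emph{every} vertex of the class.

\paragraph*{Detecting Dense Subgraphs with Few Tests.}
Our main structural lemma finds about $n/\sqrt\Delta$ vertex sets of size $\sqrt\Delta$, called \emph{tests}, such that every dense subgraph occupies a noticeable fraction of some test. There are few enough tests that we can select a hash function which behaves like an average one on almost all of them simultaneously. A constant number of color trials then leaves a set that is rare in every test. This set may still be large, but it contains no dense subgraph.

We use the lemma in two ways. Applied to $G$, it lets us ensure that the class of scale $f$ has degeneracy $\Delta/f^{\Omega(1)}$, so that a color trial on this class is cheap and leaves only a $1/f^{\Omega(1)}$ fraction of it. Applied to the conflict graph of the lists, it shows that after $O(1)$ such trials, \emph{all} survivors can be colored from their lists. As in palette sparsification \cite{ACK19}, only the conflict edges have to be stored for this purpose.

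\paragraph*{Expansion under Arbitrary Shifts.}
The second use is the delicate one. The conflict graph has small degree, so its dense subgraphs could be too small or too scattered for large tests to detect. We rule this out by a strong expansion property of the lists. The lists must also be adapted to the input graph, which we do by adding a shift to the list of each vertex. A similar difficulty arises in \cite{CCZ25}, where expansion has to survive input-dependent counters and multiplicity codes are used to guarantee this. We need more than vertex expansion, so we use a code of bounded independence found by exhaustive search.

\section{Preliminaries}

\paragraph*{Basic Terminologies.}
We write $[k]=\{1,\ldots,k\}$, and $\log$ has base $2$. For a multigraph $F$ and a vertex set $U$, let $e_F(U)$ be the number of edges inside $U$, counted with multiplicity. A set $W$ is \emph{$D$-sparse in $F$} if $e_F(U)\le D|U|$ for all $U\subseteq W$. If $F$ is not mentioned, it is $G$. By repeatedly removing a vertex of minimum degree, a $D$-sparse set can be ordered so that each vertex has at most $2D$ edges to earlier vertices.

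\paragraph*{Problem Definition.}
The set $V$ is known in advance. Each pass presents every edge once, in an arbitrary order, and the algorithm outputs a coloring after the last pass. We compute $\Delta$ in an initial pass, and we assume that $n$ exceeds a large constant. Local computation is restricted only by the space bound. In particular, the algorithm can enumerate all objects whose descriptions fit in memory, and can nest a constant number of such loops. This is what we mean by \emph{exhaustive search}.

\paragraph*{Probabilistic Tools.}
Randomness appears only in existence proofs. Besides Hoeffding's inequality and the minimax theorem, we use the following facts.
\begin{itemize}
\item If $m$ is a power of two and both $m$ and the domain size are $n^{O(1)}$, there is a family of $k$-wise independent uniform functions into a set of size $m$, each described by $O(k\log n)$ bits. It consists of truncated polynomials of degree less than $k$ over a binary field.
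\item (McDiarmid's inequality \cite{McD89}.) If $X$ is a function of independent variables, and changing the $i$-th variable changes $X$ by at most $c_i$, then $\Pr[|X-\Ex X|\ge y]\le2\exp(-2y^2/\sum_ic_i^2)$.
\item (Matrix Hoeffding inequality \cite{Tro12}.) If $X_1,\ldots,X_p$ are independent symmetric matrices of order at most $n$, with mean zero and norm at most $1$, then $\Pr[\lambda_{\max}(\sum_iX_i)\ge y]\le n\exp(-y^2/(8p))$.
\end{itemize}

\paragraph*{Deterministic Summaries.}
We often turn the edge stream into a stream of other items, according to a rule held in memory. Items take $O(\log n)$ bits and may repeat. A \emph{range} is a set $R$ of possible items, and $\#R$ is the number of stream items in $R$. In all our range families, a range has a description of $\tO(n)$ bits from which membership can be decided using the current memory. A \emph{summary} is a weighted collection of stream items, and it estimates $\#R$ by its total weight in $R$. The next lemma is the standard merge-and-reduce method \cite{Mat95,BCEG07}. We include a proof because we need the non-uniform error in part (b).

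\begin{lemma}\label{summary}
Let $\eta\in(0,1]$. For a stream of length $n^{O(1)}$, each of the following summaries can be computed deterministically in one pass.
\begin{enumerate}[(a)]
\item Given at most $2^b$ ranges, where $b\ge1$, and an upper bound $N\le n^{O(1)}$ on the stream length: a summary that estimates every $\#R$ within $\eta N$, in space $\tO(n+b/\eta^2)$.
\item If the items are the edges of a multigraph $F$ on $W\subseteq V$ with maximum degree at most $D\le n^{O(1)}$: a summary that estimates every $e_F(U)$ within $\eta D|U|$, in space $\tO(n+|W|/\eta^2)$.
\end{enumerate}
\end{lemma}
\begin{proof}
In (a), put $\nu_R=N$ and $\lambda_R=b+2$. In (b), put $N=D|W|$, and for the range $R$ of pairs inside a nonempty set $U$, put $\nu_R=D|U|$ and $\lambda_R=3|U|\ln n$. In both cases $\#R\le\nu_R$ and $\sum_R2e^{-\lambda_R}<1$. Let $r=\ceil{\log N}+1$ and $M=\ceil{\max_R2r^2\lambda_RN/(\eta^2\nu_R)}$.

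Keep $r$ buffers, where items in buffer $i\ge0$ have weight $2^i$. New items enter buffer $0$. When a buffer holds $2M$ items, pair them up, move one item of each pair to the next buffer, and discard the other. Suppose that this happens in buffer $i$ and that $a$ of the items lie in $R$. A random choice changes the estimate of $\#R$ by $2^i$ times a sum of at most $a$ independent signs. By Hoeffding's inequality and a union bound, some choice changes it by at most $2^i\sqrt{2a\lambda_R}$ for all $R$ simultaneously. We find such a choice by exhaustive search.

Let $w_i$ be the total weight of the items of $R$ that ever enter buffer $i$. This buffer is emptied at most $N/(2^{i+1}M)$ times, so by Cauchy--Schwarz its total error is $E_i\le\sqrt{\lambda_RNw_i/M}$. Also $w_0\le\nu_R$ and $w_{i+1}\le w_i+E_i$. By induction, $w_i\le2\nu_R$ and $E_i\le\eta\nu_R/r$ for all $i$. The total error is thus at most $\eta\nu_R$, and we store $O(rM)$ items.
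\end{proof}

\section{$(1+\eps)\Delta$ Coloring in Constant Passes}

We now prove \Cref{main}. In this section only, $\tO(\cdot)$ also hides powers of $1/\eps$, except in \Cref{complete}, which does not involve $\eps$.

\paragraph*{Parameters.}
Let $C_1$ be a sufficiently large absolute constant, and let $C_2$ be sufficiently large in terms of $C_1$. If $\Delta<(\eps^{-1}\log n)^{C_2}$, we store the graph and color it greedily, so assume otherwise. Set
$$q=\Delta^{1/100},\qquad g=\ceil{q^{50}}.$$
Let $f_0$ be the smallest power of two that is at least $(C_1/\eps)^{24}$. The \emph{scales} are the numbers $f_i=f_0^{2^i}$ for $0\le i\le I$, where $I$ is the largest index with $f_I\le q^{1/40}$. By the choice of $C_2$ this index exists, and $f_I>q^{1/80}$. Several subroutines will \emph{defer} some vertices, which means leaving them uncolored until the last step.

\paragraph*{Lists and Shifts.}
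For a power of two $m$, let $\grp_m$ be the additive group $\mathbb{F}_2^{\log m}$. A \emph{shift} is a map $h:V\to\grp_m$. For each scale $f$, define
\begin{equation}\label{listpar}
d=f^9\ceil{\log n},\qquad L=f^4d,\qquad m_f=\text{the largest power of two at most }\Delta/(fL).
\end{equation}
Since $f,L\le q$, we have $m_f\ge2gL$. Each scale has a \emph{code} $\ell:V\times[L]\to\grp_{m_f}$ that does not depend on the edges. It is specified in \Cref{code} and takes $\tO(n)$ bits. Under a shift $h:V\to\grp_{m_f}$, the \emph{list} of $v$ consists of the $L$ colors $(j,\ell(v,j)+h(v))$ for $j\in[L]$. These colors come from a palette of size $Lm_f\le\Delta/f$. Two vertices \emph{agree at $j$} if their $j$-th colors are equal.

\begin{definition}[light sets]
A set $P\subseteq V$, given together with a shift, is \emph{$f$-light} if for every $v\in P$ there are at most $f^2L^2$ pairs $(u,j)$ such that $u\in P$ is a neighbor of $v$ and agrees with $v$ at $j$.
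\end{definition}

Subsets of light sets are light, and subsets of sparse sets are sparse. The algorithm has four deterministic components.

\begin{lemma}\label{trial}
In $O(\eps^{-1}\log(2/\eps))$ passes and $\tO(n)$ space, we can properly color some vertices from $[K]$, where $K=\ceil{(1+\eps/2)\Delta}$, and defer at most $n/\sqrt q$ vertices, so that the set $V_0$ of all other vertices is $(\Delta/f_0)$-sparse.
\end{lemma}

\begin{lemma}\label{split}
For any scale $f$, in $O(1)$ passes and $\tO(n)$ space, we can partition $V$ into two $f$-light sets $P^1,P^2$, each with its own shift, a set $Y$ of size at most $2n/q$, and a $(\Delta/f^{1/6})$-sparse set $B$ of size at most $3n/f$.
\end{lemma}

\begin{lemma}\label{absorb}
Let $f$ be a scale, and let $W$ be $f$-light and $(\Delta/f^{1/12})$-sparse. In $O(1)$ passes and $\tO(n)$ space, we can defer $O(n/q)$ vertices of $W$ and properly color all the others with $O(\Delta/f^{1/24})$ colors. The constant in the number of colors does not depend on $C_1$ or $C_2$.
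\end{lemma}

\begin{lemma}\label{complete}
Let $k\ge\max\{9,\log n\}$. For any value of $\Delta$, a proper partial coloring with uncolored set $Y$ can be extended to all of $V$, using colors from $[\Delta+1]$ on $Y$, in $O(1+\log\Delta/\log k)$ passes and $\tO(n+k^{20}|Y|)$ space.
\end{lemma}

\begin{proof}[Proof of \Cref{main}]
First apply \Cref{trial}. Then apply \Cref{split} to all $O(\log\log\Delta)$ scales in parallel, obtaining sets $P_i^1,P_i^2,Y_i,B_i$ for scale $f_i$. Each $v\in V_0$ chooses the smallest $i$ with $v\notin B_i$. If there is no such $i$, or if $v\in Y_i$, we defer $v$. Otherwise $v\in P_i^a$ for some $a\in\{1,2\}$, and we put $v$ in the class $W_i^a$.

The class $W_i^a$ is $f_i$-light. For $i\ge1$, minimality gives $W_i^a\subseteq B_{i-1}$, so the class is $(\Delta/f_i^{1/12})$-sparse. For $i=0$ the same holds because $W_0^a\subseteq V_0$. We can therefore apply \Cref{absorb} to all classes in parallel, with palettes disjoint from each other and from $[K]$. This takes
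$$\sum_{i=0}^IO(\Delta/f_i^{1/24})=O(\eps\Delta/C_1)\le\eps\Delta/4$$
additional colors.

The number of deferred vertices is at most $n/\sqrt q+O((I+1)n/q)+3n/f_I\le4n/q^{1/80}$. We color them from $[\Delta+1]\subseteq[K]$ by \Cref{complete} with $k=q^{1/1600}$, which takes $O(1)$ passes and $\tO(n)$ space. Altogether we use at most $K+\eps\Delta/4\le(1+\eps)\Delta$ colors.
\end{proof}

The next two subsections develop the tools shared by the first three lemmas. \Cref{complete} is proved in \Cref{sec:exact}.

\subsection{Tests for Dense Subgraphs}

A \emph{test} is a set of exactly $g$ vertices, and a \emph{packing} is a collection of disjoint tests. A \emph{test family} $\tests$ is a sequence of at most $q$ packings, which we also regard as a multiset of tests. Thus $|\tests|\le n/q^{49}$, and each vertex lies in at most $q$ tests. Every test family used by the algorithm will fit in $\tO(n)$ bits.

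\begin{definition}[proximity graphs]
A \emph{$d$-dimensional proximity graph} $\Gamma$ on $S\subseteq V$ is given by labels $z:S\to\{0,1\}^d$ and a radius in $\{0,\ldots,d\}$. It joins two distinct vertices when the Hamming distance of their labels is at most the radius. It is \emph{thin} if its maximum degree is less than $g$. It \emph{carries} an edge $uv$ of a multigraph if $u$ and $v$ are adjacent in $\Gamma$.
\end{definition}

\begin{lemma}\label{tests}
Let $2^{14}\le x\le q^{1/7}$, and let $d\ge x^3\log n$ be an integer. Let $F$ be a multigraph on $W\subseteq V$ with maximum degree at most $D\le n^{O(1)}$. Suppose that every thin $d$-dimensional proximity graph on any $S\subseteq W$ carries at most $D|S|/(12x)$ edges of $F$. Then in one pass over $F$ and $\tO(n+x^6|W|)$ space, we can find a test family $\tests$ with the following property: every $X\subseteq W$ that satisfies $|X\cap T|\le g/x^4$ for all $T\in\tests$ is $(D/x)$-sparse in $F$.
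\end{lemma}

The hypothesis always holds for $F=G[W]$ and $D=\Delta$. Indeed, $G$ is simple, so a thin graph on $S$ carries at most $g|S|/2\le\Delta|S|/(12x)$ of its edges.

\begin{proof}
Put $\gamma=1/(3x)$ and $\beta=\gamma^3/128$. Call $U\subseteq W$ \emph{dense} if $e_F(U)>\gamma D|U|$. For a packing $\pack$ in $W$, let $\Pi_\pack=\frac1g\sum_{T\in\pack}\one_T\one_T^\top$. This is an orthogonal projection, and $\one_U^\top\Pi_\pack\one_U=\frac1g\sum_{T\in\pack}|T\cap U|^2$.

\begin{claim}
For every probability distribution on dense sets $U$, there is a packing $\pack$ in $W$ with $\Ex[\one_U^\top\Pi_\pack\one_U/|U|]\ge\beta$.
\end{claim}
\begin{proof}[Proof of claim]
Let $\pi(U)$ be the probability of $U$ divided by $|U|$. Define
$$w_v=\sum_{U\ni v}\pi(U),\qquad w_{uv}=\sum_{U\ni u,v}\pi(U),\qquad J(u,v)=\frac{w_{uv}}{w_u+w_v-w_{uv}},$$
ignoring the vertices with $w_v=0$. We write $w(S)=\sum_{v\in S}w_v$. Then $w(W)=1$ and $\sum_{uv\in F}w_{uv}>\gamma D$.

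Build $\pack$ greedily. As long as some vertex $v$ has $g$ uncovered vertices $u$ with $J(u,v)\ge\gamma/8$, add these $g$ vertices as a test $T$. Each of them satisfies $w_{uv}\ge(\gamma/8)\max\{w_u,w_v\}$. By Cauchy--Schwarz,
$$\sum_{U\ni v}\pi(U)|T\cap U|^2\ge\frac1{w_v}\Big(\sum_{u\in T}w_{uv}\Big)^2\ge\frac1{w_v}\cdot\frac{\gamma gw_v}{8}\cdot\frac{\gamma w(T)}8.$$
If $Z$ is the set of covered vertices at the end, the expectation in the claim is therefore at least $\gamma^2w(Z)/64$. It remains to show that $w(Z)\ge\gamma/2$.

We encode $J$ by short labels, using one-bit min-wise hashing \cite{Bro97,Cha02}. Give each set $U$ in the support an independent fair bit and an independent exponential clock of rate $\pi(U)$. Give each vertex the bit of the earliest set containing it. Two vertices $u,v$ have the same earliest set with probability $J(u,v)$, so their bits differ with probability $(1-J(u,v))/2$. Repeat this $d$ times independently. Since $d\ge1024\gamma^{-2}\ln n$, Hoeffding's inequality gives labels for which every relative Hamming distance differs from its mean by less than $\gamma/32$.

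Let $\Gamma$ be the proximity graph on the uncovered vertices with these labels and radius $\floor{d(1/2-3\gamma/32)}$. It contains all pairs with $J\ge\gamma/4$ and no pair with $J<\gamma/8$. By the stopping rule, $\Gamma$ is thin, and so are its induced subgraphs. Now divide the edges of $F$ into three groups.
\begin{itemize}
\item Edges with an endpoint in $Z$ contribute at most $Dw(Z)$ to $\sum_{uv\in F}w_{uv}$.
\item Edges with $J(u,v)<\gamma/4$ have $w_{uv}\le\frac\gamma4(w_u+w_v)$, so they contribute at most $\gamma D/4$.
\item All other edges are carried by $\Gamma$. Let $S_y$ be the set of uncovered vertices with $w_v>y$. By hypothesis, $\Gamma[S_y]$ carries at most $\gamma D|S_y|/4$ edges. Since $w_{uv}\le\min\{w_u,w_v\}$, these edges contribute at most $\int_0^\infty\frac{\gamma D}4|S_y|\,dy\le\gamma D/4$.
\end{itemize}
The total exceeds $\gamma D$, so $w(Z)\ge\gamma/2$.
\end{proof}

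Suppose that dense sets exist. By the minimax theorem, there is a distribution on packings such that $M=\Ex\,\Pi_\pack$ satisfies $\one_U^\top M\one_U\ge\beta|U|$ for every dense $U$. Sample $p=\ceil{33\beta^{-2}\ln n}=O(x^6\log n)$ packings independently, and note that $p\le q$. By the matrix Hoeffding inequality, with positive probability the average $\bar\Pi$ of their projections satisfies $\lambda_{\max}(M-\bar\Pi)\le\beta/2$. In that case, every dense $U$ has a sampled packing with
$$\frac{\beta|U|}2\le\frac1g\sum_{T\in\pack}|T\cap U|^2\le\frac{|U|}g\max_{T\in\pack}|T\cap U|.$$
Since $\beta/2>x^{-4}$, there are $p$ packings such that every dense set meets one of their tests in more than $g/x^4$ vertices. This is also true, vacuously, if there are no dense sets.

The algorithm computes estimates $\tilde e(U)$ by \Cref{summary}(b) with $\eta=\gamma$. It then searches exhaustively for $p$ packings such that every $U$ with $\tilde e(U)>2\gamma D|U|$ meets some test in more than $g/x^4$ vertices. All such sets $U$ are dense, so the search succeeds. If $X$ is as in the statement, every $U\subseteq X$ has $\tilde e(U)\le2\gamma D|U|$, and hence $e_F(U)\le3\gamma D|U|=D|U|/x$.
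\end{proof}

\subsection{Selecting Shifts Deterministically}

Let $m\le4\Delta$ be a power of two. A \emph{constraint} is a triple $(u,v,a)$ with $u\in V$, $v\in(V\setminus\{u\})\cup\{\bot\}$ and $a\in\grp_m$. A shift $h$ \emph{fires} this constraint if $h(u)+h(v)=a$, where $h(\bot)=0$. The constraint \emph{avoids} a set $Y\subseteq V$ if $u,v\notin Y$. A random shift fires each constraint with probability $1/m$. We show how to match this rate on exponentially many ranges at once. As in \cite{ACGS23}, we fix the shift one block of bits at a time.

\begin{lemma}\label{shift}
Consider a stream of constraints in which each vertex of $V$ occurs at most $\mu m$ times, where $1\le\mu\le n$. Let $\ranges$ be a family of at most $2^{n/q^{40}}$ ranges. In $O(1)$ passes and $\tO(n)$ space, we can find a shift $h$ and a set $Y$ with $|Y|\le n/q^4$ such that, for each $R\in\ranges$, at most $\#R/m+\mu n/q^4$ stream constraints in $R$ are fired and avoid $Y$.
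\end{lemma}
\begin{proof}
Add the range of all constraints to $\ranges$. Then $|\ranges|\le2^b$ for $b=\ceil{n/q^{40}}+1\le3n/q^{40}$. Let $t=q^5$, and write $\grp_m=\grp_{m_1}\times\cdots\times\grp_{m_r}$ with $m_i\le t$ and $r=O(1)$. Put $D_i=\mu m/(m_1\cdots m_i)$.

Start with $Y=\emptyset$. After $i$ blocks of $h$ have been fixed, call a constraint \emph{live} if it avoids $Y$ and its equation holds in these blocks. Let $\#_iR$ count the live constraints in $R$. We maintain that each vertex occurs in at most $tD_i$ live constraints, and that
\begin{equation}\label{live}
\#_iR\le\frac{\#R}{m_1\cdots m_i}+\frac{5i\,nD_i}t\qquad\text{for all }R\in\ranges.
\end{equation}
Both properties hold for $i=0$. By \eqref{live}, there are at most $2nD_i$ live constraints in total.

For a candidate next block $h':V\to\grp_{m_{i+1}}$, let $X_R(h')$ count the live constraints in $R$ whose equation also holds in that block. If the values of $h'$ are independent and uniform, then $\Ex X_R=\#_iR/m_{i+1}$. Changing $h'(v)$ changes $X_R$ by at most the number of live constraints containing $v$. The squares of these numbers sum to at most $\sigma^2:=4ntD_i^2$. Integrating McDiarmid's inequality gives
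$$\Ex(X_R-\Ex X_R)^{2b}\le2\,b!\,(\sigma^2/2)^b\le(b\sigma^2)^b.$$
Each term in the expansion of this moment depends on at most $4b$ values of $h'$. So the bound also holds when $h'$ is drawn from a $4b$-wise independent family $\mathcal{H}$, which has size $2^{O(b\log n)}$. By Markov's inequality, $X_R$ exceeds its mean by more than $2\sigma\sqrt b$ with probability at most $4^{-b}$. Moreover $2\sigma\sqrt b\le\xi:=nD_i/t^2$. Hence some $h'\in\mathcal{H}$ satisfies $X_R(h')\le\#_iR/m_{i+1}+\xi$ for all $R$.

Apply \Cref{summary}(a) to the live constraints with $N=2nD_i$ and $\eta=1/(2t^2)$. This estimates all the numbers $\#_iR$ and $X_R(h')$, for $R\in\ranges$ and $h'\in\mathcal{H}$, within $\xi$. The space is $\tO(n+bt^4)=\tO(n)$. Search for an $h'$ whose estimates satisfy the above inequalities with $3\xi$ in place of $\xi$. One exists, and any such $h'$ satisfies
$$X_R(h')\le\#_iR/m_{i+1}+5\xi\le\#_iR/m_{i+1}+5nD_{i+1}/t.$$
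This proves \eqref{live} for $i+1$. In one more pass, add to $Y$ all vertices that now occur in more than $tD_{i+1}$ live constraints. There are at most $4n/t$ of them.

At the end $D_r=\mu$, and the lemma follows from $5r/t\le1/q^4$.
\end{proof}

\begin{corollary}\label{load}
Let $\tests$ be a test family and let $1/2\le\theta\le n/2$. Suppose that all vertices occurring in constraints lie in $W$, and that each vertex occurs at most $\theta m$ times as a first entry and at most $\theta m$ times as a second entry. In $O(1)$ passes and $\tO(n)$ space, we can find a shift $h$ and a set $Y\subseteq W$ with $|Y|\le n/q$ such that
$$\sum_{u\in W}c(u)\le\theta(|W|+n/q),\qquad\sum_{u\in T\cap W}c(u)\le\theta(|T\cap W|+g/q)\quad\text{for all }T\in\tests.$$
Here $c(u)$ is the number of fired constraints that have first entry $u$ and avoid $Y$. The values $c(u)$ are also computed.
\end{corollary}
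\begin{proof}
Let $Z$ range over $V$ and all unions of tests from a single packing. There are at most $1+q2^{n/g}$ such sets. Apply \Cref{shift} with $\mu=2\theta$ to the ranges ``the first entry lies in $Z$'', and compute $c$ in one pass. For every $Z$ we get
$$\sum_{u\in Z\cap W}c(u)\le\theta|Z\cap W|+2\theta n/q^4.$$
Taking $Z=V$ gives the first inequality. Next, let $Z$ be the union of the tests in one packing that violate the second inequality. Then $\theta|Z|/q\le2\theta n/q^4$, so $|Z|\le2n/q^3$. Add $Z\cap W$ to $Y$ for every packing, and recompute $c$. No value increases, the violating tests now have sum zero, and $|Y|\le n/q^4+2n/q^2\le n/q$.
\end{proof}

\subsection{Proof of \Cref{trial}}

We run the color trials of \cite{ACS22,CCZ26}, but we require progress inside every test.

\paragraph*{Algorithm Description.}
Compute a test family $\tests$ for $G$ by \Cref{tests} with $x=f_0$ and $D=\Delta$. Let $m$ be the power of two in $[K,2K)$, and identify $[K]$ with a subset of $\grp_m$. Let $W$ denote the set of vertices that are neither colored nor deferred, so that initially $W=V$. In each round, every $u\in W$ generates the following constraints:
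\begin{itemize}
\item $(u,v,0)$ for each neighbor $v\in W$;
\item $(u,\bot,a)$ for each colored neighbor, where $a$ is the color of that neighbor;
\item $(u,\bot,a)$ for each $a\in\grp_m\setminus[K]$.
\end{itemize}
Since $m\le4\Delta$, these are at most $\Delta+m-K\le(1-\eps/8)m$ constraints, and $u$ is a second entry at most $\Delta$ times. Apply \Cref{load} with $\theta=1-\eps/8$. Defer $Y$, and give the color $h(u)$ to every $u\in W\setminus Y$ with $c(u)=0$. Perform $r=\ceil{40\eps^{-1}\ln f_0}$ rounds.

\paragraph*{Proof of Correctness.}
The three types of constraints ensure that the coloring stays proper and inside $[K]$. Every vertex that remains in $W$ has $c(u)\ge1$. So a round replaces $|T\cap W|$ by at most $\theta|T\cap W|+g/q$, and at the end
$$|T\cap W|\le\theta^rg+\frac{8g}{\eps q}\le\frac g{f_0^5}+\frac{8g}{\eps q}\le\frac g{f_0^4}$$
for every test $T$. By \Cref{tests}, $V_0=W$ is $(\Delta/f_0)$-sparse. We deferred at most $rn/q\le n/\sqrt q$ vertices, and we used $O(r)$ passes and $\tO(f_0^6n)=\tO(n)$ space.\qed

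\subsection{Proof of \Cref{split}}

For large $f$, we cannot afford accurate tests on all of $V$. We therefore make two attempts. The first makes the set of failed vertices small, and the second makes it sparse.

\paragraph*{Algorithm Description.}
An \emph{attempt} takes a set $W$ and a test family $\tests$. For every ordered pair $(u,v)$ of adjacent vertices of $W$ and every $j\in[L]$, it generates the constraint $(u,v,\ell(u,j)+\ell(v,j))$ over $\grp_{m_f}$. This constraint is fired exactly when $u$ and $v$ agree at $j$. Since $\Delta L\le2fL^2m_f$, we can apply \Cref{load} with $\theta=2fL^2$. Apart from the exceptional set of that corollary, a vertex $u\in W$ \emph{succeeds} if $c(u)\le f^2L^2$ and \emph{fails} otherwise.

Make a first attempt on $V$ with no tests. Let $P^1$ and $A$ be the sets of successful and failed vertices. Compute a test family $\tests$ for $G[A]$ by \Cref{tests} with $x=f^{1/6}$ and $D=\Delta$. Make a second attempt on $A$ with $\tests$, and let $P^2$ and $B$ be its successful and failed vertices. Let $Y$ be the union of the two exceptional sets.

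\paragraph*{Proof of Correctness.}
The sets $P^1$ and $P^2$ are $f$-light by construction, and $|Y|\le2n/q$. A failed vertex has $c(u)>\theta f/2$. By \Cref{load}, an attempt therefore has at most $3n/f$ failed vertices, and at most $3g/f$ in each of its tests. So $|B|\le|A|\le3n/f$, and computing $\tests$ takes space $\tO(n+x^6|A|)=\tO(n)$. Finally, $|B\cap T|\le3g/f\le g/x^4$ for all $T\in\tests$, so $B$ is $(\Delta/f^{1/6})$-sparse.\qed

\subsection{Proof of \Cref{absorb}}

Fix the scale $f$ and the parameters in \eqref{listpar}.

\subsubsection{Data Structures and Subroutines}

\paragraph*{The Code.}
The following expansion property will let us apply \Cref{tests} to the conflict graph of the lists. It holds for all shifts, and hence for those selected in \Cref{split}.

\begin{lemma}\label{code}
In $\tO(n)$ space and without reading the stream, we can find a code $\ell$ with the following property. For every shift $h$, every $S\subseteq V$ with $|S|\le n/f^{30}$, and every thin $d$-dimensional proximity graph $\Gamma$ on $S$, there are at most $10d|S|$ pairs $(v,j)\in S\times[L]$ such that $v$ agrees at $j$ with one of its neighbors in $\Gamma$.
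\end{lemma}
\begin{proof}
Draw $\ell$ from a $10d\floor{n/f^{30}}$-wise independent family. Its description has $\tO(n)$ bits. Fix a size $1\le s\le n/f^{30}$. The number of choices for a set $S$ of size $s$, the restriction of $h$ to $S$, the labels and the radius is at most $(nm_f2^d)^s(d+1)\le2^{4ds}$. Fix one such choice for which $\Gamma$ is thin.

Suppose that the property fails for this choice. For each $j$, take a spanning forest of the graph formed by the edges of $\Gamma$ whose endpoints agree at $j$. A forest has at least half as many edges as non-isolated vertices, so we can select $k=5ds$ edges from these forests altogether. An edge $uv$ in the $j$-th forest gives the equation
$$\ell(u,j)+\ell(v,j)=h(u)+h(v).$$
Any fixed system of $k$ such equations coming from forests is linearly independent and involves at most $2k$ values of $\ell$. It therefore holds with probability $m_f^{-k}$. Since $\Gamma$ is thin, there are at most $\binom{gLs}{k}\le(gL)^k$ systems. So the property fails for this choice with probability at most $(gL/m_f)^k\le2^{-5ds}$.

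The total failure probability is at most $\sum_{s\ge1}2^{-ds}<1$. A good code can be found and verified by exhaustive search, since $S$, $h$ and the labels take $\tO(n)$ bits.
\end{proof}

\paragraph*{Thinning a Sparse Set.}
We also need color trials for a set that is sparse but may contain vertices of high degree. Here it matters which endpoint of a conflict stays uncolored.

\begin{lemma}\label{thin}
Let $W$ be $(\Delta/f^{1/12})$-sparse and let $\tests$ be a test family. In $O(1)$ passes and $\tO(n)$ space, we can defer $O(n/q)$ vertices of $W$ and properly color some others with $O(\Delta/f^{1/24})$ fresh colors, so that the remaining set $W'\subseteq W$ satisfies $|W'|\le n/f^{30}$ and $|W'\cap T|\le g/f^{30}$ for all $T\in\tests$.
\end{lemma}
\begin{proof}
Let $m$ be the largest power of two at most $\Delta/f^{1/24}$, and let $\delta=\Delta/(f^{1/12}m)$. Then $\Delta\le qm$ and $2\delta\le4f^{-1/24}\le f^{-1/48}\le1/2$. We describe a round that uses $m$ fresh colors, defers at most $5n/q$ vertices, and leaves a set $W'$ with
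\begin{equation}\label{round}
|W'|\le2\delta|W|+n/q,\qquad|W'\cap T|\le2\delta|W\cap T|+g/q\quad\text{for all }T\in\tests.
\end{equation}
Repeating the round $48\cdot31$ times proves the lemma, because $f^{-31}+2/q\le f^{-30}$.

For $\lambda\in[0,1]^\tests$, let $\phi_\lambda(v)=\sum_{T\ni v}\lambda_T\in[0,q]$ and $Z_{\lambda,y}=\{v\in W:\phi_\lambda(v)\ge y\}$. Call $\lambda$ a \emph{grid point} if its coordinates are multiples of $n^{-3}$. Grid points give at most $(n^3+1)^{|\tests|}(n+1)\le2^{n/q^{40}}$ different sets $Z_{\lambda,y}$, and $W$ is one of them.

Generate one constraint $(u,v,0)$ for each edge $uv$ of $G[W]$. Apply \Cref{shift} with $\mu=q$, using one range for the pairs inside each of these sets. This gives a shift $h$ and a set $Y_0$, which we may take to lie in $W$. Let $F$ consist of the edges of $G[W\setminus Y_0]$ that are monochromatic under $h$. Since $W$ is sparse, for every grid point $\lambda$ and every $y$ we have
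$$e_F(Z_{\lambda,y})\le\delta|Z_{\lambda,y}|+n/q^3.$$
In particular $|F|\le\delta|W|+n/q^3$, so we can store $F$ in one pass.

Let each edge of $F$ divide one unit of charge between its endpoints, and let $a(T)$ be the total charge received by the vertices of $T$. By the minimax theorem,
$$\min_a\sum_{T\in\tests}\max\{0,\,a(T)-\delta|T\cap W|\}=\max_{\lambda\in[0,1]^\tests}\Big(\sum_{uv\in F}\min\{\phi_\lambda(u),\phi_\lambda(v)\}-\delta\sum_{v\in W}\phi_\lambda(v)\Big).$$
The expression in parentheses equals $\int_0^q(e_F(Z_{\lambda,y})-\delta|Z_{\lambda,y}|)\,dy$, which is at most $n/q^2$ at a grid point. Rounding any $\lambda$ down to a grid point decreases the expression by at most $|F|q/n^3\le1$. So the minimum is at most $2n/q^2$.

Take an optimal charging. At most $4n/(qg)$ tests have $a(T)>\delta|T\cap W|+g/(2q)$. Let $Y$ consist of $Y_0$ and the vertices of $W$ in these tests, so that $|Y|\le5n/q$. Let $W'$ be the set of vertices of $W\setminus Y$ with charge at least $1/2$. Then $|W'|\le2|F|$ and $|W'\cap T|\le2a(T)$, and $W'$ is disjoint from the overcharged tests. This gives \eqref{round}. Also, every edge of $F$ has an endpoint in $W'\cup Y$. The algorithm finds sets $Y\supseteq Y_0$ and $W'$ with these properties by exhaustive search, defers $Y$, and colors $W\setminus(W'\cup Y)$ by $h$.
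\end{proof}

\subsubsection{Algorithm Description}

We first thin $W$ until its conflict graph fits in memory. Then we compute tests for the conflict graph, thin again with respect to these tests, and color what remains from the lists. Throughout, lists and agreements refer to the shift under which $W$ is light. The details are in \Cref{alg}.

\begin{algorithm}[h]
\caption{$\textsc{ColorLightSet}(W)$}\label{alg}
apply \Cref{thin} to $W$ with no tests, and let $W_1$ be the remaining set\;
store all triples $(u,v,j)$ such that $u,v\in W_1$ are adjacent and agree at $j$\;
call the $j$-th color of $v\in W_1$ \emph{usable} if $v$ agrees at $j$ with at most $2f^2L$ neighbors in $W_1$\;
build a multigraph $H$ on $W_1$ with one copy of the edge $uv\in E$ for each color that is usable for both $u$ and $v$\;
compute a test family $\tests$ for $H$ by \Cref{tests} with $x=f^3$ and $D=f^2L^2$\;
apply \Cref{thin} to $W_1$ and $\tests$, and let $W_2$ be the remaining set\;
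by exhaustive search, properly color $W_2$ with usable colors from the lists, treating their palette as fresh\;
\end{algorithm}

\subsubsection{Proof of Correctness}

\paragraph*{Passes, Space and Colors.}
The algorithm makes $O(1)$ passes, defers $O(n/q)$ vertices, and uses $O(\Delta/f^{1/24})+\Delta/f$ colors. Since $W_1$ is light and $|W_1|\le n/f^{30}$, it stores at most $|W_1|f^2L^2=|W_1|f^{28}\ceil{\log n}^2=\tO(n)$ triples. The tests take space $\tO(n+f^{18}|W_1|)=\tO(n)$. The stored triples determine whether a coloring of $W_2$ from the lists is proper. It remains to show that such a coloring exists.

\begin{lemma}\label{sparse}
The multigraph $H$ satisfies the hypotheses of \Cref{tests}, and $W_2$ is $(L^2/f)$-sparse in $H$.
\end{lemma}
\begin{proof}
We have $2^{14}\le x\le q^{1/7}$ and $d=x^3\ceil{\log n}$. By lightness, $H$ has maximum degree at most $D$. Let $\Gamma$ be a thin $d$-dimensional proximity graph on $S\subseteq W_1$. Consider an edge $uv$ of $H$ that is carried by $\Gamma$ and comes from an agreement at $j$. Both $(u,j)$ and $(v,j)$ are among the at most $10d|S|$ pairs counted in \Cref{code}. By usability, each pair arises from at most $2f^2L$ edges of $H$. So the number of edges carried by $\Gamma$ is at most
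$$\frac12\cdot10d|S|\cdot2f^2L=\frac{10D|S|}{f^4}\le\frac{D|S|}{12x}.$$
Hence \Cref{tests} applies. By \Cref{thin}, $|W_2\cap T|\le g/f^{30}\le g/x^4$ for all $T\in\tests$. So $W_2$ is $(D/x)$-sparse in $H$, and $D/x=L^2/f$.
\end{proof}

\begin{lemma}
There is a proper coloring of $G[W_2]$ in which every vertex receives one of its usable colors.
\end{lemma}
\begin{proof}
By lightness, each vertex has at least $L/2$ usable colors. By \Cref{sparse}, we can order $W_2$ so that each vertex has at most $2L^2/f$ edges of $H$ to earlier vertices. Process the vertices in this order. If the current vertex has at least $L/4$ usable colors not taken by its neighbors in $G$, give it one of them uniformly at random. Otherwise leave it uncolored.

Fix a vertex $v$. For an earlier neighbor $u$, let $\xi_u$ indicate that $u$ takes a color that is usable for $v$. Conditioned on all choices before $u$, this has probability at most $4H_{uv}/L$, where $H_{uv}$ is the multiplicity of $uv$ in $H$. These bounds sum to at most $8L/f$, so $\Ex\,2^{\sum_u\xi_u}\le e^{8L/f}$. The vertex $v$ stays uncolored only if $\sum_u\xi_u>L/4$, which has probability at most $e^{8L/f}2^{-L/4}<1/n$. With positive probability, all vertices are colored.
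\end{proof}

This completes the proof of \Cref{absorb}.

\section{$\Delta+1$ Coloring via Nested Color Packages}\label{sec:exact}

It remains to prove \Cref{complete} and \Cref{exact}. This section makes no assumption on $\Delta$. As in \cite{ACGS23,CCZ26}, each uncolored vertex narrows down its palette step by step, and we use the slack counters of \cite{ACGS23}. A round in \cite{ACGS23} colors a constant fraction of the uncolored vertices. A round in \cite{CCZ26} colors almost all of them, but needs $(1+\eps)\Delta$ colors. Using summaries, we color almost all of them with $\Delta+1$ colors.

\begin{lemma}\label{extend}
Let $k$ be an integer with $\max\{9,\log n\}\le k\le\Delta$. A proper partial coloring with uncolored set $Y$ can be extended to all but $3|Y|/k$ vertices, using colors from $[\Delta+1]$, in $O(\log\Delta/\log k)$ passes and $\tO(n+k^{20}|Y|)$ space.
\end{lemma}

\begin{proof}[Proof of \Cref{complete}]
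Let $k_j=k^{(41/40)^j}$ and $Y_0=Y$. While $k_j<\Delta$, apply \Cref{extend} with parameter $\ceil{k_j}$ to the uncolored set $Y_j$. This leaves a set $Y_{j+1}$ of size at most $3|Y_j|/k_j\le|Y_j|/\sqrt{k_j}$. So $k_j^{20}|Y_j|$ never increases, which gives the space bound. The numbers of passes form a geometric series with sum $O(\log\Delta/\log k)$. Once $k_j\ge\Delta$, at most $\Delta|Y_j|\le k^{20}|Y|$ edges touch $Y_j$. We store them in one pass and finish greedily.
\end{proof}

\begin{proof}[Proof of \Cref{exact}]
Apply \Cref{complete} with $Y=V$. Take $k=\max\{9,\log n\}$ for the first statement and $k=\max\{9,\log n,\Delta^{\alpha/20}\}$ for the second.
\end{proof}

\subsection{Selection with Quotas}

The following building block turns a choice that is good for every vertex into a computable choice that is nearly good for most vertices.

\begin{lemma}\label{select}
Suppose that each stream item is owned by a vertex of $Y$, and that $v$ owns at most $s(v)$ items, where $1\le s(v)\le n$ is known. Consider $2^{O(|Y|\log n)}$ \emph{choices}. Each choice $\omega$ specifies a range of \emph{kept} items and a \emph{quota} $a_\omega(v)$ for every $v\in Y$, both computable from memory. Assume that under some choice no vertex keeps more items than its quota. Then in two passes and $\tO(n+k^{20}|Y|)$ space, we can find a choice $\omega$ and a set of at most $4|Y|/k^3$ \emph{violators} such that every other vertex $v$ keeps at most $a_\omega(v)+s(v)/k^7$ items.
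\end{lemma}
\begin{proof}
Repeat each item of $v$ exactly $\rho(v)=\ceil{n/s(v)}$ times. Since $n\le\rho(v)s(v)\le2n$, the new stream has length at most $N=2n|Y|$. For each choice $\omega$ and each $S\subseteq Y$, consider the range of kept items owned by $S$. Apply \Cref{summary}(a) with $\eta=k^{-10}$. Search for an $\omega$ whose estimate is at most $\sum_{v\in S}\rho(v)a_\omega(v)+\eta N$ for every $S$. By assumption, one exists.

In a second pass, find the set $S$ of vertices $v$ that exceed their quota by more than $s(v)/k^7$. Then $|S|n/k^7\le2\eta N$, so $|S|\le4|Y|/k^3$.
\end{proof}

\subsection{Proof of \Cref{extend}}

\subsubsection{Data Structures}

Let $r=\ceil{\log_k(\Delta+1)}$, so that $r\le k$. For $0\le i\le r$, the \emph{packages} of level $i$ are obtained by cutting $[\Delta+1]$ into consecutive intervals of length $k^{r-i}$, the last of which may be shorter. The packages form a tree in which each node has at most $k$ children and the leaves are single colors. The \emph{slack} $s(v,Q)$ of a vertex $v\in Y$ in a package $Q$ is $|Q|$ minus the number of neighbors of $v$ that already have a color in $Q$. The slack in a package is the sum of the slacks in its children.

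The algorithm keeps an order $\prec$ on $Y$, a set of \emph{active} vertices, and a package $Q_v$ for each active vertex $v$. Write $s(v)=s(v,Q_v)$, and let $b(v)$ be the number of active neighbors $u\prec v$ with $Q_u=Q_v$. Put $\theta_i=1-1/k+3i/k^3$, and note that $\theta_r<1$.

\begin{invariant}\label{inv}
After stage $i$, every active vertex $v$ has a package of level $i$, and it satisfies $s(v)\ge1$ and $b(v)\le\theta_is(v)$.
\end{invariant}

\subsubsection{Algorithm Description}

\paragraph*{Stage $0$.}
Set $Q_v=[\Delta+1]$ and compute $s(v)$ for all $v\in Y$. Vertex $v$ owns an item $(v,u)$ for each neighbor $u\in Y$. A choice consists of an order $\prec$ on $Y$ and a set $Y'\subseteq Y$ with $|Y'|\ge(1-2/k)|Y|$. It keeps $(v,u)$ if $v\in Y'$ and $u\prec v$, and the quota of $v$ is $(1-2/k)s(v)$. Apply \Cref{select}, and activate the vertices of $Y'$ that are not violators.

\paragraph*{Stage $i+1$.}
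In one pass, compute the slack of each active vertex $v$ in each child of $Q_v$. Call a child $Q$ \emph{open} for $v$ if $s(v,Q)\ge s(v)/k^4$. Vertex $v$ owns an item $(v,u)$ for each neighbor $u$ counted by $b(v)$. A choice assigns an open child $Q'_v$ to every active vertex $v$. It keeps $(v,u)$ if $Q'_u=Q'_v$, and the quota of $v$ is $(\theta_i+2/k^3)s(v,Q'_v)$. Apply \Cref{select} to the active vertices, deactivate the violators, and replace each $Q_v$ by $Q'_v$.

\medskip
After stage $r$, each active vertex takes the only color in its package.

\subsubsection{Proof of Correctness}

\begin{lemma}
The hypotheses of \Cref{select} hold in every stage, and Invariant~\ref{inv} is maintained.
\end{lemma}
\begin{proof}
In stage $0$, a vertex $v$ with $y$ neighbors in $Y$ has $s(v)\ge y+1$. As in \cite{AY25}, consider a uniformly random order. The number of earlier neighbors of $v$ is uniform on $\{0,\ldots,y\}$, so it exceeds $(1-2/k)(y+1)$ with probability at most $2/k$. Hence for some order at least $(1-2/k)|Y|$ vertices meet their quota, and we can take these as $Y'$. After the selection, every active vertex has $b(v)\le(1-2/k+k^{-7})s(v)\le\theta_0s(v)$.

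In stage $i+1$, vertex $v$ owns $b(v)\le s(v)$ items. Its open children have total slack at least $(1-k^{-3})s(v)$. To see that a good choice exists, let the active vertices choose in the order $\prec$. When $v$ chooses, all neighbors counted by $b(v)$ have already chosen. By averaging, some open child $Q$ has been chosen by at most
$$\frac{b(v)}{(1-k^{-3})s(v)}\cdot s(v,Q)\le(\theta_i+2/k^3)\,s(v,Q)$$
of them, and $v$ takes this child. So \Cref{select} applies. For the selected choice, openness gives $s(v)/k^7\le s(v,Q'_v)/k^3$. Every vertex that stays active therefore keeps at most $\theta_{i+1}s(v,Q'_v)$ items. Its new slack is a positive integer, again by openness.
\end{proof}

After stage $r$, each active vertex $v$ has $|Q_v|=1$ and $s(v)\ge1$. So $s(v)=1$, and no previously colored neighbor uses the color in $Q_v$. Also $b(v)\le\theta_r<1$, so no two adjacent active vertices have the same package. The extended coloring is therefore proper. The number of vertices left uncolored is at most
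$$\frac{2|Y|}k+(r+1)\cdot\frac{4|Y|}{k^3}\le\frac{3|Y|}k.$$
There are $r+1=O(\log\Delta/\log k)$ stages, each taking three passes and $\tO(n+k^{20}|Y|)$ space. This proves \Cref{extend}.

\end{document}
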